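\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{Mori fibre structures on a very general hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\AF}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\dra}{\dashrightarrow}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\dv}{div}

\begin{document}

\maketitle

\paragraph{Abstract.} We show that a very general complex hypersurface of degree $d\ge 2k+5$, whatever its dimension, is not birational to a Mori fibre space with fibres of dimension at most $k$. In particular, it has no conic bundle structure if $d\ge7$ and no del Pezzo fibration if $d\ge9$. We also show that the least fibre dimension is asymptotic to $d$ when the dimension $n\ge d-1$ satisfies $\log n=o(d)$. This answers a problem of de Fernex for very general hypersurfaces, and gives an asymptotic form of a bound conjectured by Pukhlikov.

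\section{Description of the fibrations}

Varieties are irreducible and, unless another field is named, defined over $\CC$.

\begin{definition}
A uniruled fibration on a variety $Y$ is a dominant rational map $Y\dra S$ whose general fibres have positive dimension and uniruled components. The base $S$ may be a point. The least relative dimension $\dim Y-\dim S$ of such a map is denoted by $\fd(Y)$. If $Y$ is not uniruled, then $\fd(Y)=\infty$.
\end{definition}

We identify a fibration with its \emph{base field} $L=\CC(S)\subset\CC(Y)$. If a finite group acts on $Y$ and maps $L$ to itself, the fibration is called \emph{invariant}.

\paragraph{Enlarging the base field.} Let $L$ define a uniruled fibration of relative dimension $k$. We shall use three standard operations.
\begin{itemize}
\item[{\bf(A)}] Replacing $L$ by its algebraic closure in $\CC(Y)$ makes the general fibre irreducible. This preserves $k$ and invariance.
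\item[{\bf(B)}] The relative maximal rationally connected quotient \cite[IV.5]{KRC} gives a field $L'\supset L$ for which the general fibre is rationally connected, of dimension between $1$ and $k$. If $Y$ dominates a non-uniruled variety $B$, then $\CC(B)\subset L'$. Otherwise the images of rational curves in the fibres would cover $B$.
\item[{\bf(C)}] The relative minimal model program \cite[Corollary 1.3.3]{BCHM} gives a Mori fibre space birational to $Y$ whose base field contains $L$.
\end{itemize}
The fibres of a Mori fibre space are uniruled. So $\fd(Y)$ is also the least fibre dimension of a Mori fibre space birational to $Y$.

\paragraph{The hypersurface.} Throughout, $X=\{F=0\}\subset\PP^{n+1}$ is a hypersurface of degree $d\ge2$ and dimension $n\ge2$. It is \emph{very general} in the sense that, in some coordinates, the coefficients of $F$ are algebraically independent over $\QQ$.

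If $d\ge n+2$, then $X$ is not uniruled. If $d\le n+1$, then $X$ is a Fano variety of index $r=n+2-d$. The fibres of a general linear projection $X\dra\PP^{r-1}$ are Fano hypersurfaces of degree $d$ in $\PP^d$, so
\begin{equation}\label{upper}
\fd(X)\le d-1.
\end{equation}

\begin{lemma}\label{pencil}
Let $F_0$ be any form of degree $d$. There are a smooth affine curve $T$ and a regular function $t$ on $T$, vanishing at exactly one point $0\in T$, such that the variety
$$
{\cal X}=\{F_0+tF=0\}\subset\PP^{n+1}\times T
$$
has a uniruled fibration of relative dimension $\fd(X)$ whose base field contains $\CC(T)$, provided that $\fd(X)<\infty$. The curve $T$ may be replaced by a neighbourhood of a point over $0$ on any finite cover.
\end{lemma}
{\bf Proof.} Let $t$ first be an indeterminate. The coefficients of $F_0+tF$ are algebraically independent over $\QQ$, as one sees from the highest power of $t$ in a relation. Hence some field isomorphism $\CC\simeq\overline{\CC(t)}$ carries $F$ to $F_0+tF$. It carries a fibration on $X$ to a fibration on the geometric generic fibre of the pencil. The latter is defined over a finite extension $\CC(T)$ of $\CC(t)$, and over every larger one. $\square$

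\section{Description of two degenerations}\label{degen}

In this section $d\le n+1$.

\paragraph{Degeneration along an intersection of quadrics.} Let $d\ge7$, and put
$$
e=\left\lfloor\frac{d-1}2\right\rfloor\ge3,\qquad c=\left\lfloor\frac n2\right\rfloor+1 .
$$
Take general quadratic forms $q_1,\dots,q_c$. If $n$ is odd, take also a general linear form $q_0$. Let $I$ be the set of indices used. The variety
$$
B=\{q_j=0,\ j\in I\}\subset\PP^{n+1}
$$
is smooth of dimension $c-1$ and has trivial canonical class. In particular, it is not uniruled.

Fix a point $o\in B\setminus X$. Choose affine coordinates $x_1,\dots,x_{n+1}$ centred at $o$ such that $x_1,\dots,x_{c-1}$ are local parameters on $B$, and regard forms as polynomials in these coordinates. Put
$$
(a_j,e_j)=\begin{cases}
(x_1,\ e+1), & j=0,\\
(x_j,\ e), & 1\le j\le c-1,\\
(1,\ e), & j=c.
\end{cases}
$$
The polynomial $F_0=\sum_{j\in I}a_jq_j^{e_j}$ has degree at most $2e+1\le d$, so we may regard it as a form of degree $d$.

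Let $M=e(e+1)$, and choose $T$ in Lemma \ref{pencil} so that $t=\theta^M$ for a regular function $\theta$. Let $U$ be an affine neighbourhood of $o$ in our chart on which $F$ does not vanish. Define ${\cal Z}\subset U\times\AF^I\times T$ by
$$
q_j=\theta^{M/e_j}z_j\quad(j\in I),\qquad \sum_{j\in I}a_jz_j^{e_j}+F=0 .
$$
Over $T\setminus\{0\}$ this is an open subset of ${\cal X}$. Its fibre over $0$ is
\begin{equation}\label{Z}
Z=\Big\{\sum_{j\in I}a_j(x)z_j^{e_j}+F(x)=0\Big\}\subset(B\cap U)\times\AF^I .
\end{equation}
Since $F\ne0$ on $U$, the projection $Z\to B\cap U$ is smooth. Its generic fibre is geometrically irreducible, so $Z$ is smooth and irreducible of the expected dimension $n$. Thus ${\cal Z}$ is smooth over $T$ along $Z$, and $Z$ is a prime divisor on a smooth birational model of ${\cal X}$.

\paragraph{Degeneration to two components.} Let $p$ be a prime with $m=d-p-3\ge0$. Put $\ell=\lfloor m/2\rfloor$, and assume that
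\begin{equation}\label{cond}
n\le\binom m\ell,\qquad \ell<p .
\end{equation}
As $n\ge d-1\ge m+4$, this forces $m\ge5$. Put $b=m-\ell+1\ge4$ and $N=n-b$. Then $2\le N\le\binom m\ell$, and $\binom m\ell$ is the number of monomials of degree $\ell$ in $b$ variables.

Denote the homogeneous coordinates by $s_0,\dots,s_{b+1},y_1,\dots,y_N$. Choose distinct monomials $h_1=s_1^\ell,h_2,\dots,h_N$ of degree $\ell$ in $s_0,\dots,s_{b-1}$. Let $A=\{g(s)=0\}\subset\PP^{b+1}$ be a smooth hypersurface of degree $b+2$ through the point $(1:0:\dots:0)$, such that the functions $u_j=s_j/s_0$, $1\le j\le b$, are local parameters there. The canonical class of $A$ is trivial, so $A$ is not uniruled. Put
$$
F_1=g(s),\qquad F_2=\sum_{i=1}^Nh_i(s)y_i^p-s_bs_0^{p+\ell-1},\qquad Y_i=\{F_i=0\}.
$$
The degrees of $F_1$ and $F_2$ add up to $d$. The hypersurface $Y_1$ is a cone over $A$. The form $F_2$ is linear in $s_b$ with coprime coefficients, so $Y_2$ is irreducible and rational.

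Let $K=\CC(A)$. The generic fibre of $Y_1\dra A$ contains the affine space $\AF^N_K$, on which $F_2$ cuts out
\begin{equation}\label{V}
V=\{\varphi(y)=u_b\},\qquad \varphi(y)=\sum_{i=1}^Nh_i(1,u_1,\dots,u_{b-1})\,y_i^p .
\end{equation}
This variety is smooth and geometrically irreducible. Its closure $W$ is a component of $Y_1\cap Y_2$. At the generic point of $W$ the two hypersurfaces are smooth and meet transversally. We choose the coordinates $s,y$ so that $W\not\subset X$.

\section{Formulation of the main theorem}

\begin{theorem}\label{main}
Let $X$ be a very general complex hypersurface of degree $d$ and dimension $n$.

\noindent (i) For every $n$,
$$
\fd(X)\ge\left\lfloor\frac{d-3}2\right\rfloor .
$$

\noindent (ii) If $p$ is a prime, $m=d-p-3\ge0$ and $n\le\binom m{\lfloor m/2\rfloor}$, then
$$
\fd(X)\ge p-1 .
$$
\end{theorem}

\begin{corollary}\label{cor}
(i) If $d\ge2k+5$, then $X$ is not birational to a Mori fibre space with fibres of dimension at most $k$. In particular, $X$ is not birational to a conic bundle if $d\ge7$, or to a del Pezzo fibration if $d\ge9$.

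\noindent (ii) There is an absolute constant $C$ such that, for $d\le n+1$,
$$
d-C\,(d^{0.525}+\log n)\le\fd(X)\le d-1 .
$$

\noindent (iii) If $X$ is Fano of index $r$, then every fibration $X\dra S$ with rationally connected fibres of positive dimension satisfies
$$
\dim S\le r-1+C\,(d^{0.525}+\log n).
$$
\end{corollary}

\paragraph{Earlier results.} De Fernex \cite[Problem 14]{dFs} asked for a degree bound that excludes Mori fibre structures of a given fibre dimension on Fano hypersurfaces. For conic bundles on a very general hypersurface, Koll\'ar \cite{K95} obtained the bound $d\ge3\lceil(n+3)/4\rceil$. Fiammengo \cite{Fi} recently improved it to $d\ge3\lceil(n+2)/4\rceil$, and asked about all degrees $d\ge4$. Fibrations into curves of higher genus are treated in \cite{CCJS}, also for degrees that grow linearly with $n$. Degree bounds independent of $n$ are known for stable irrationality \cite{Ho,BBPZ}, but that property does not exclude a conic bundle. The bound in Corollary \ref{cor}(i) is independent of $n$, and by \eqref{upper} no bound can be better than $d\ge k+2$.

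Pukhlikov \cite[Conjecture 1]{Pu} conjectured, among other things, that $\dim S\le r-1$ for smooth hypersurfaces with $d\ge\lfloor(n+5)/2\rfloor$. This amounts to equality in \eqref{upper}. The method of maximal singularities gives this equality in index one \cite{IM,dF}, and for general hypersurfaces of index two and large dimension \cite{Pu}. For very general $X$, Corollary \ref{cor} gives it in the whole conjectured range up to an error $O(d^{0.525})$.

\paragraph{Remark.} We do not prove Pukhlikov's exact bound, and our arguments apply only to very general hypersurfaces. They also leave open the conic bundle question in degrees $4$, $5$ and $6$.

\section{Vertical divisors and double loci}

The first lemma is a form of Matsusaka's specialization argument; compare \cite[IV.1]{KRC} and \cite{CCJS}.

\begin{lemma}\label{vertical}
Let $L$ define a uniruled fibration of relative dimension $k$ on a normal variety $Y$. Let $D\subset Y$ be a prime divisor whose valuation is non-trivial on $L$. Then the residue field $\bar L\subset\CC(D)$ of $L$ defines a uniruled fibration of relative dimension $k$ on $D$. If a finite group preserves $L$ and $D$, then it preserves $\bar L$.
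\end{lemma}
{\bf Proof.} Write $L=\CC(S)$. The transcendence degree of $\CC(D)$ over $\bar L$ is at most $k$, so $\bar L$ has transcendence degree $\dim S-1$. By Zariski's lemma \cite[Lemma 2.45]{KM}, after changing models we have a morphism $f:Y\to S$ of smooth projective varieties which maps $D$ onto a prime divisor $D_S$ with function field $\bar L$. The general fibres of $D\to D_S$ have dimension $k$.

Through a general point of $Y$ passes a rational curve of bounded degree contracted by $f$. Passing to limits, we get a contracted rational curve through every point of $Y$. Near a general point of $D$, the set $f^{-1}(D_S)$ coincides with $D$. So the curve through such a point lies in $D$. The last assertion is clear. $\square$

\medskip
Nicaise and Ottem \cite{NO} used the intersection of two components of a degeneration to obstruct stable rationality. We need a statement of this kind for fibrations. A \emph{retraction} of a variety onto a subvariety $W$ is a rational map to $W$ that is defined at the generic point of $W$ and restricts to the identity on $W$.

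\begin{proposition}\label{double}
Let $Y_i=\{F_i=0\}$, $i=1,2$, be irreducible hypersurfaces whose degrees add up to $d$. Let $W\not\subset X$ be a component of $Y_1\cap Y_2$, at whose generic point $Y_1$ and $Y_2$ are smooth and transversal. If neither $Y_1$ nor $Y_2$ has a retraction onto $W$, then $\fd(W)\le\fd(X)$.
\end{proposition}
{\bf Proof.} We may assume that $k=\fd(X)$ is finite. Lemma \ref{pencil} with $F_0=F_1F_2$ gives a uniruled fibration ${\cal X}\dra{\cal S}$ over $T$ of relative dimension $k$. We take ${\cal S}$ normal and projective over $T$. By flattening the graph, and changing ${\cal S}$ birationally, we obtain a projective birational morphism ${\cal X}^\flat\to{\cal X}$ and a morphism ${\cal X}^\flat\to{\cal S}$ all of whose fibres have dimension $k$. Let ${\cal Y}\to{\cal X}^\flat$ be a projective resolution on which the reduced fibre $\Delta$ over $0$ has simple normal crossings.

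\paragraph{A chain of components.} At the generic point of $W\times\{0\}$, the scheme ${\cal X}$ is a surface germ $xy=\sigma^\nu$ with residue field $\CC(W)$. Here $\sigma$ is a local parameter on $T$ and $\nu\ge1$. On the minimal resolution of this germ, the branches $Y_1$ and $Y_2$ are joined by a chain of curves, and the nodes of the chain have residue field $\CC(W)$. Any other resolution is obtained by blowing up closed points. Such a blow-up either lengthens the chain or leaves it unchanged.

Hence $\Delta$ has distinct components $Z_0,\dots,Z_l$, where $Z_0$ and $Z_l$ are the strict transforms of $Y_1$ and $Y_2$, and there are components $W_i$ of $Z_{i-1}\cap Z_i$, $1\le i\le l$, that map birationally onto $W$. Each $W_i$ then maps birationally onto its image in ${\cal X}^\flat$. Therefore
\begin{equation}\label{fibres}
\text{the general fibres of $W_i$ over its image in ${\cal S}$ have dimension $\le k$.}
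\end{equation}

\paragraph{The first contraction that meets the chain.} The divisor $K_{\cal Y}+\Delta$ is not pseudoeffective over ${\cal S}$, because $\Delta$ is vertical and the general fibre is uniruled. For small $\varepsilon>0$ the pair $({\cal Y},\Delta-\varepsilon\dv(t))$ is klt. By \cite[Corollary 1.3.3]{BCHM}, a $(K_{\cal Y}+\Delta)$-minimal model program over ${\cal S}$ ends with a Mori fibre space. All the pairs that occur are dlt \cite[Corollary 3.44]{KM}.

Let $\rho:{\cal Y}'\to{\cal U}$ be the first extremal contraction for which some $W_i$ lies in the union of the contracted curves. It exists, since the last contraction has this property if no earlier one does. The preceding steps are isomorphisms at the generic points of all the $W_i$, and we keep the same letters for strict transforms on ${\cal Y}'$.

The varieties $Z_i$ and $W_i$ are log canonical centres of a dlt pair. So they are normal, and adjunction gives effective boundaries $\Delta_{Z_i}$ and $\Delta_{W_i}$ on them \cite[Theorems 4.16 and 4.19]{KS}. Each $W_j\subset Z_i$ with $j\in\{i,i+1\}$ occurs in $\Delta_{Z_i}$ with coefficient one. The divisors $-(K_{Z_i}+\Delta_{Z_i})$ and $-(K_{W_i}+\Delta_{W_i})$ are $\rho$-ample.

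Suppose that $\rho$ is not generically finite on some $W_i$. On a general fibre of the Stein factorization of $\rho|_{W_i}$, the canonical class is negative on general complete intersection curves. This fibre is therefore uniruled \cite{MM}. Its dimension is at most $k$ by \eqref{fibres}. Thus $\fd(W)\le k$, as required.

\paragraph{The remaining case.} Suppose now that $\rho$ is generically finite on every $W_j$. Choose $W_i$ in the union of the contracted curves. A contracted curve through a general point of $W_i$ lies over $0\in T$, hence in $Z_{i-1}$ or $Z_i$, and it does not lie in $W_i$.

So for one of these two components, say $Z_*$, the union of the contracted curves in $Z_*$ is a closed set that contains the divisor $W_i$ but does not have it as a component. This set is therefore all of $Z_*$. Let $Z_*\to R$ be the Stein factorization of $\rho|_{Z_*}$. Since $\rho$ is generically finite on the $W_j$, we have $\dim R=n-1$, and each member $W_j$ of the chain lying on $Z_*$ dominates $R$. A general fibre $\Gamma$ is a smooth curve in the smooth locus of $Z_*$, and
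$$
0>(K_{Z_*}+\Delta_{Z_*})\cdot\Gamma\ge-2+\sum_{W_j\subset Z_*}W_j\cdot\Gamma .
$$
Thus the sum has only one term, and $W_i\cdot\Gamma=1$. It follows that $Z_*$ is an end of the chain and that $W_i\to R$ is birational. The composition $Z_*\to R\dra W_i$ is then a retraction of $Y_1$ or $Y_2$ onto $W$, contrary to the hypothesis. $\square$

\section{Invariant fibrations}

We use two results about Fano varieties.
\begin{itemize}
\item[{\bf(D)}] Let $(P,\Delta)$ be a projective log canonical pair with $-(K_P+\Delta)$ nef. Suppose that $\Delta\ge\sum c_jD_j$, where $c_j\ge0$ and the $D_j$ are non-zero effective integral divisors, proportional to one another up to $\QQ$-linear equivalence. Then $\sum c_j\le\dim P+1$. This is a case of the non-negativity of the complexity \cite[Corollary 1.3]{BMSZ}.
\item[{\bf(E)}] For $e\ge4$, a smooth hypersurface of degree $e$ in $\PP^e$ is birationally superrigid \cite{IM,dF}. In particular, it is not birational to a Mori fibre space over a base of positive dimension.
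\end{itemize}

\begin{proposition}\label{diagonal}
Let $e\ge3$, $N\ge1$ and $e_1,\dots,e_N\ge e$. Let $G=\prod_{j=1}^N\mu_{e_j}$ act on
$$
V=\{1+w^e+w_1^{e_1}+\dots+w_N^{e_N}=0\}\subset\AF^{N+1}
$$
by scaling $w_1,\dots,w_N$. Then every invariant uniruled fibration on $V$ has relative dimension at least $e-1$.
\end{proposition}
{\bf Proof.} Fix $e$ and suppose that there is a counterexample. Choose one with $N$ least, and then with the relative dimension $k\le e-2$ least. By (A), we may assume that its base field $L=\CC(S)$ is algebraically closed in $\CC(V)$.

The equation of $V$ is non-degenerate with respect to its Newton simplex. If $1/e+\sum1/e_j<1$, then $(1,\dots,1)$ is an interior point of the simplex, and a smooth projective model of $V$ has a non-zero holomorphic form of top degree \cite{Kh}. Since $V$ is uniruled, this is impossible. Hence
\begin{equation}\label{many}
N\ge e-1,\quad\text{with equality only if all $e_j=e$.}
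\end{equation}

\paragraph{The fixed divisors.} Each $V_j=V\cap\{w_j=0\}$ is an invariant prime divisor. It is a variety of the same kind, with $N-1\ge1$ in place of $N$. By Lemma \ref{vertical} and the minimality of $N$, the valuation of $V_j$ is trivial on $L$. So restriction embeds $L$ in $\CC(V_j)$. The factor $\mu_{e_j}$ acts trivially on $V_j$, and therefore on $L$. Thus all of $G$ acts trivially on $L$.

Take an equivariant smooth projective model of $V$ that maps to a projective model $S$ of $L$ and on which the $V_j$ appear as divisors. The $G$-equivariant minimal model program over $S$ (see \cite{BCHM,Pr}) ends with a $G$-Mori fibre space $V'\to S'$. By the minimality of $k$, we have $\CC(S')=L$.

None of the $V_j$ is contracted on the way. Indeed, a contracted divisor is covered by rational curves that map to points of $S$ \cite{Ka}. Then $L\subset\CC(V_j)$ would be an invariant uniruled fibration of relative dimension $k-1\ge1$, against the minimality of $N$.

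The $V_j$ are therefore invariant divisors on $V'$ that dominate $S'$. The invariant relative Picard number is one, so they are $\QQ$-Cartier and numerically proportional over $S'$ to $-K_{V'}$, with positive coefficients.

\paragraph{The quotient of a fibre.} A general fibre $\Phi$ of $V'\to S'$ is a terminal Fano variety of dimension $k$, on which $G$ acts faithfully. Let $\pi:\Phi\to P=\Phi/G$ be the quotient, and write $K_\Phi=\pi^*(K_P+\Delta)$, where $\Delta$ is the branch divisor with its standard coefficients. The pair $(P,\Delta)$ is klt and $-(K_P+\Delta)$ is ample.

Let $D_j$ be the reduced image of $V_j\cap\Phi$. These divisors have no common components, and $\pi^*D_j=e_jV_j|_\Phi$. Hence
$$
\Delta\ge\sum_{j=1}^N\Big(1-\frac1{e_j}\Big)D_j .
$$
Numerical and $\QQ$-linear equivalence agree on $\Phi$, so the $D_j$ are $\QQ$-Cartier and $\QQ$-linearly proportional. Apply (D) to $(P,\Delta+\varepsilon D_1)$ with small $\varepsilon>0$. We obtain
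$$
N\Big(1-\frac1e\Big)<k+1\le e-1,
$$
that is, $N<e$. By \eqref{many}, $N=e-1$ and $V$ is an open subset of the Fermat hypersurface of degree $e$ in $\PP^e$.

As $k<e-1=\dim V$, the base $S$ has positive dimension. For $e\ge4$ this contradicts (C) and (E). For $e=3$ we have $\Phi=\PP^1$, on which $G=\mu_3\times\mu_3$ cannot act faithfully. $\square$

\paragraph{Proof of Theorem \ref{main}(i).} We may assume that $7\le d\le n+1$, and we use the first degeneration of Section \ref{degen}. The base field given by Lemma \ref{pencil} contains $t$, which vanishes on $Z$. By Lemma \ref{vertical}, $Z$ has a uniruled fibration of relative dimension $\fd(X)$. By (B), it then has one of relative dimension $k\le\fd(X)$ whose base field $L$ contains $\CC(B)$.

Let $B'$ be the cover of a neighbourhood of $o\in B$ given by
$$
\tau_j^M=x_j,\qquad 1\le j\le c-1 .
$$
Its Galois group is $H=\mu_M^{c-1}$. There is one point $o'$ over $o$, and the $\tau_j$ are local parameters at $o'$. After shrinking $B'$ invariantly, we may assume that the subsets
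$$
B'_i=\{\tau_1=\dots=\tau_i=0\},\qquad 0\le i\le c-1,
$$
are smooth and irreducible. In particular $B'_{c-1}=\{o'\}$. Put
$$
w_0=\tau_1^{e}z_0\ \ (\text{if }0\in I),\qquad w_j=\tau_j^{e+1}z_j\ \ (1\le j\le c-1),\qquad w_c=z_c .
$$
By \eqref{Z}, the variety $Z\times_BB'$ is equivariantly birational to
$$
Z'=\Big\{\sum_{j\in I}w_j^{e_j}+F=0\Big\}\subset B'\times\AF^I .
$$
Since $e$ and $e+1$ are coprime, $H$ acts on the coordinates $w_j$ through the whole group $G=\prod_{j\ne c}\mu_{e_j}$.

The compositum $L\cdot\CC(B')$ defines an $H$-invariant uniruled fibration of relative dimension $k$ on $Z'$. Let $Z'_i$ be the part of $Z'$ over $B'_i$. It is smooth, irreducible and invariant. Apply Lemma \ref{vertical} in turn to the divisors $Z'_i\subset Z'_{i-1}$. At each step the base field contains the restrictions of $\tau_i,\dots,\tau_{c-1}$, so the valuation of $Z'_i$ is non-trivial on it.

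We end with a $G$-invariant uniruled fibration of relative dimension $k$ on
$$
Z'_{c-1}=\Big\{\sum_{j\in I}w_j^{e_j}+F(o)=0\Big\}.
$$
As $F(o)\ne0$, Proposition \ref{diagonal} applies, with $w=w_c$ after rescaling. Hence $\fd(X)\ge k\ge e-1=\lfloor(d-3)/2\rfloor$. $\square$

\section{Anisotropic forms}

The next proposition is an incompressibility statement, in the tradition of Rost's degree formula \cite{Me} and of Karpenko and Merkurjev's theorem on quadrics \cite{KaM}. The passage from $\chi({\cal O})$ to degrees of closed points is taken from \cite{ELW}. Diagonal forms with monomial coefficients were used by Schreieder \cite{Sch} to obtain logarithmic bounds in the stable rationality problem.

\begin{proposition}\label{aniso}
Let $K$ be a field with a discrete valuation $v$, a uniformizer $u$, and residue field $\kappa$ of characteristic zero. Let $\varphi$ be a form of prime degree $p$ in $N\ge2$ variables over the valuation ring. Assume that every closed point of $Q=\{\bar\varphi=0\}\subset\PP^{N-1}_\kappa$ has degree divisible by $p$. Let $V=\{\varphi(y)=u\}\subset\AF^N_K$. Then:

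\noindent (i) $V(K)=\emptyset$;

\noindent (ii) if a dominant rational map $V\dra S$ over $K$ has geometrically rationally connected generic fibre of dimension $k\ge1$, then $k\ge p-1$.
\end{proposition}
{\bf Proof.} In any valued extension of $K$ whose residue field has no point on $Q$, every non-zero vector $y$ satisfies
\begin{equation}\label{norm}
v(\varphi(y))=p\min_iv(y_i).
\end{equation}
This gives (i). To prove (ii), suppose that $1\le k\le p-2$, and put $L=K(S)$ and $E=K(V)$.

\paragraph{A second point of $V$.} Let $\Phi$ be a smooth projective model over $L$ of the generic fibre, chosen with a morphism to the projective closure $\bar V=\{\varphi(y)=uz^p\}$. We have $\chi({\cal O}_\Phi)=1$. The denominator of the Todd polynomial in degree $k$ involves only primes at most $k+1<p$. So by Riemann--Roch, $\Phi$ has a zero-cycle of degree prime to $p$, and hence a closed point whose residue field $L'$ has degree prime to $p$ over $L$.

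Let $(y':z')\in\bar V(L')$ be the image of this point. One of the field factors $E'$ of $L'\otimes_LE$ has degree prime to $p$ over $E$. Over $E'$ we now have two points of $\bar V$: the generic point $(y:1)$ and the point $(y':z')$. Note that
\begin{equation}\label{small}
\operatorname{trdeg}_KL'=N-1-k<N-1 .
\end{equation}

\paragraph{Reduction of the two points.} Put $x_i=y_i/y_1$ and $x=(1,x_2,\dots,x_N)$. The field $E$ is obtained from $K(x_2,\dots,x_N)$ by adjoining $y_1$, where $y_1^p=u/\varphi(x)$. The Gauss extension of $v$ to $K(x_2,\dots,x_N)$ is therefore totally ramified in $E$. The residue field is $\kappa(\bar x)=\kappa(\PP^{N-1})$. Since $p\nmid[E':E]$, some extension of $v$ to $E'$ has a residue field $\kappa'$ of degree prime to $p$ over $\kappa(\bar x)$.

The hypersurface $Q$ has no $\kappa'$-point. Otherwise, specializing $\bar x$ to a general $\kappa$-point would give a zero-cycle on $Q$ of degree prime to $p$. Thus \eqref{norm} holds in $E'$. In particular $z'\ne0$, and we take $z'=1$. Then
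$$
\varphi(y'/y_1)=u/y_1^p=\varphi(x)
$$
is a unit, so $\min_iv(y'_i/y_1)=0$. The reduction $\bar x'$ of $y'/y_1$ is a non-zero vector over $\kappa'$ with
\begin{equation}\label{equal}
\bar\varphi(\bar x')=\bar\varphi(\bar x)\ne0 .
\end{equation}

\paragraph{Comparison of degrees.} Choose a normal projective variety $\Gamma$ over $\kappa$, with function field $\kappa'$, on which $\bar x$ and $\bar x'$ define morphisms $\pi,\pi':\Gamma\to\PP^{N-1}$. Put
$$
H=-\min_i\dv(\bar x_i),\qquad H'=-\min_i\dv(\bar x'_i),
$$
omitting any zero coordinates. These are Cartier divisors representing $\pi^*{\cal O}(1)$ and $\pi'^*{\cal O}(1)$. We have
$$
\dv\bar\varphi(\bar x)=\pi^*Q-pH,\qquad \dv\bar\varphi(\bar x')=\pi'^*Q-pH' .
$$
By \eqref{equal}, $p(H-H')=\pi^*Q-\pi'^*Q$ as divisors. So the Cartier divisor $H-H'$ is supported on $\pi^{-1}(Q)\cup\pi'^{-1}(Q)$, and every closed point of this set has degree divisible by $p$. Hence
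$$
H^{N-1}-H'^{\,N-1}=(H-H')\cdot\sum_{i=0}^{N-2}H^iH'^{\,N-2-i}\equiv0\pmod p .
$$
But $H^{N-1}=[\kappa':\kappa(\bar x)]$ is prime to $p$. So $H'^{\,N-1}\ne0$, and $\pi'$ is dominant.

The ratios of the $\bar x'_i$ thus have transcendence degree $N-1$ over $\kappa$. Consequently the ratios of the $y'_i$ have transcendence degree at least $N-1$ over $K$. They lie in $L'$, which contradicts \eqref{small}. $\square$

\paragraph{Proof of Theorem \ref{main}(ii).} We may assume that $d\le n+1$. If $\ell=\lfloor m/2\rfloor\ge p$, then $d\ge3p+3$, and the assertion follows from part (i). So assume \eqref{cond}, and use the second degeneration of Section \ref{degen}.

We first check that Proposition \ref{aniso} applies to \eqref{V}. Let $v$ be the valuation of $K=\CC(A)$ along the branch of $u_b=0$ through $(1:0:\dots:0)$. Then $u_b$ is a uniformizer. The residue field $\kappa$ has a lexicographic valuation with value group $\ZZ^{b-1}$, which sends $u_1,\dots,u_{b-1}$ to the standard basis. The coefficients of $\bar\varphi$ are distinct monomials in these elements, with exponents at most $\ell<p$. Their values are therefore distinct modulo $p$.

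Let $\kappa''/\kappa$ be a finite extension of degree prime to $p$. As the residue characteristic is zero, the lexicographic valuation has an extension to $\kappa''$ with ramification index prime to $p$. The values of the coefficients stay distinct modulo $p$ in the larger value group. So the non-zero terms of $\bar\varphi(y)$ have distinct values for any $y\ne0$ over $\kappa''$, and their sum is not zero. This is the required hypothesis on $Q$.

Next, $\fd(W)\ge p-1$. Indeed, by (B), any uniruled fibration on $W$ can be refined to one with rationally connected fibres whose base field contains $K$. This is a fibration of $V$ over $K$, and Proposition \ref{aniso}(ii) applies to it.

It remains to exclude retractions onto $W$. There is none from $Y_2$, since $Y_2$ is rational and $W$ dominates the non-uniruled variety $A$. Suppose that $Y_1\dra W$ is a retraction. The composition $Y_1\dra W\dra A$ contracts the general linear spaces of the cone $Y_1$, so it factors through a rational self-map of $A$. Restriction to $W$ shows that this self-map is the identity. The retraction thus gives a rational map $\AF^N_K\dra V$ over $K$, and hence a $K$-point of $V$. This contradicts Proposition \ref{aniso}(i).

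Proposition \ref{double} now gives $\fd(X)\ge\fd(W)\ge p-1$. $\square$

\section{Proof of Corollary \ref{cor}}

{\it (i)} If $d\ge2k+5$, then Theorem \ref{main}(i) gives $\fd(X)\ge k+1$. Conic bundles and del Pezzo fibrations are the cases $k=1$ and $k=2$.

\medskip
\noindent{\it (ii)} The upper bound is \eqref{upper}. Let $m_0$ be the least integer with $\binom{m_0}{\lfloor m_0/2\rfloor}\ge n$. Since $\binom m{\lfloor m/2\rfloor}\ge2^m/(m+1)$, we have $m_0=O(\log n)$. The central binomial coefficients are non-decreasing, so Theorem \ref{main}(ii) applies to every prime
$$
p\le x=d-3-m_0 .
$$
By the theorem of Baker, Harman and Pintz \cite{BHP}, there is an absolute constant $x_0$ such that the interval $[x-x^{0.525},x]$ contains a prime whenever $x\ge x_0$. In that case
$$
\fd(X)\ge d-4-m_0-d^{0.525}.
$$
If $x<x_0$, then $d=O(\log n)$, and the lower bound is trivial for large $C$.

\medskip
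\noindent{\it (iii)} We have $\dim S\le n-\fd(X)$ and $n-d=r-2$. So the assertion follows from (ii). $\square$

\end{document}
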